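\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollaryu}{Corollary}
\theoremstyle{definition}
\newtheorem*{definitionu}{Definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarku}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
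\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\chr}{char}

\title[Good reduction of varieties of Kummer type]{Good reduction of hyperk\"ahler varieties of generalised Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a N\'eron--Ogg--Shafarevich criterion for all hyperk\"ahler varieties of generalised Kummer type, of any dimension $2n\geq4$ and any degree, when the residue characteristic does not divide $6(n+1)$. Such a variety has potentially good reduction if and only if inertia acts on $H^2$ through a finite quotient. Over a field of characteristic zero, it has good reduction over an unramified extension if and only if its cohomology is unramified. No form of semistable reduction is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
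\tableofcontents

\section*{Introduction}

Fix an excellent Henselian discrete valuation ring $\cO_K$. Write $K$ for its fraction field and $k$ for its residue field, which we assume perfect, of characteristic $p\geq0$. Let $I_K\subset G_K$ be the inertia subgroup of the absolute Galois group.

\begin{definitionu}
A smooth projective variety $X/K$ has \emph{good reduction} if it is the generic fibre of a smooth and proper algebraic space over $\cO_K$. It has \emph{potentially good reduction} if this holds after a finite extension of $K$.
\end{definitionu}

Good reduction forces the $\ell$-adic cohomology of $X$ to be unramified for $\ell\neq p$. For abelian varieties the converse is the criterion of N\'eron--Ogg--Shafarevich \cite{ST68}. For K3 surfaces, converse statements were proved by Matsumoto \cite{Mat15}, Liedtke--Matsumoto \cite{LM18} and Chiarellotto--Lazda--Liedtke \cite{CLL17,CLL19}. These start from a semistable model, whose existence is in general a hypothesis, and rely on the minimal model program for threefolds.

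The natural next case is that of hyperk\"ahler varieties of higher dimension. Over a complex disc, Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV18} showed that a family with finite monodromy on $H^2$ becomes birational to a smooth family after a finite base change. Their proof also uses semistable reduction and minimal models, which are not available in these dimensions when $p>0$. We prove the criterion by a different method, for one of Beauville's two infinite series of deformation types.

\subsection*{Good reduction of varieties of Kummer type}
Fix $n\geq2$. We call a characteristic \emph{good} if it is zero or does not divide $6(n+1)$.

\begin{definitionu}
Let $X$ be a smooth projective variety over a field $F$. If $\chr F=0$, then $X$ is \emph{of Kummer type} if some complex model of $X$ is deformation equivalent to a generalised Kummer variety $K_n(A)$ of dimension $2n$. If $\chr F>0$, we require $X_{\bar F}$ to have a smooth projective lift, over a complete DVR of characteristic zero, whose generic fibre is of Kummer type.
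\end{definitionu}

Our first result holds in both mixed and equal characteristic.

\begin{theoremn}\label{thm:A}
Assume that $p$ is good. Let $X/K$ be of Kummer type and let $\ell\neq p$ be a prime. The following are equivalent:
\begin{enumerate}
\item $I_K$ acts on $H^2(X_{\bar K},\Q_\ell)$ through a finite quotient;
\item $I_K$ acts on $H^3(X_{\bar K},\Q_\ell)$ through a finite quotient;
\item $X$ has potentially good reduction.
\end{enumerate}
\end{theoremn}

The model in (3) is a model of $X$ itself, rather than of a birational variety. There is no condition on the Picard number or on the degree of a polarisation, which may be divisible by $p$. In characteristic zero we also control the field extension, as \cite[Theorem 1.3]{LM18} does for K3 surfaces.

\begin{theoremn}\label{thm:B}
In the situation of Theorem \ref{thm:A}, assume that $\chr K=0$. The following are equivalent:
\begin{enumerate}
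\item $H^i(X_{\bar K},\Q_\ell)$ is unramified for all $i$;
\item $X$ has good reduction over a finite unramified extension of $K$.
\end{enumerate}
\end{theoremn}

\begin{remarku}
One cannot use $H^2$ alone here. If $A$ is a ramified quadratic twist of an abelian surface with good reduction, then $H^2$ of $K_n(A)$ is unramified, but $H^3$ is not.
\end{remarku}

\begin{corollaryu}
Let $X$ be of Kummer type over a number field, and suppose that the Mumford--Tate group of $H^2(X_\C,\Q)$ is commutative. Then $X$ has potentially good reduction at every finite place not dividing $6(n+1)$.
\end{corollaryu}

To our knowledge, these are the first such criteria in positive residue characteristic for a whole deformation type of hyperk\"ahler varieties of dimension greater than two. We do not treat the other deformation types or the primes dividing $6(n+1)$, and we do not prove that the special fibres of our models are projective.

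\subsection*{The method}
Polarised varieties of Kummer type have four moduli, while polarised abelian surfaces have three. So the general $X$ does not come from an abelian surface, and one cannot argue by reducing a moduli space of sheaves on such a surface, as is done for supersingular symplectic varieties in \cite{FHL26}.

We use instead an idea of Bayer, Perry, Pertusi and Zhao, described in \cite{Per26}. The derived category of an abelian surface is the equivariant category of an involution $Q$ on the derived category of its Kummer surface $S$, and the pair $(S,Q)$ has more deformations than the abelian surface. Over $\C$, they obtain in this way an open subset of the moduli space of polarised varieties of Kummer type. Moduli of equivariant objects were studied earlier by Beckmann--Oberdieck \cite{BO22}, and K3 surfaces were attached to sixfolds of Kummer type by Floccari \cite{Flo24}.

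Our task is to make this construction integral. The surface $S$ is elliptic, so its reduction is governed by results of Matsumoto and Ito. A lattice computation shows that no $(-2)$-class on the special fibre obstructs the extension of the stability condition, and from this we extend $Q$. We then perturb the stability condition on the special fibre alone, and use Langton's method \cite{Lan75} to show that the resulting moduli space is proper. The same specialisation argument shows that every variety of Kummer type in good characteristic arises from the construction.

\subsection*{Organisation}
In \S\ref{sec:stab} we recall the facts we use on stability conditions. In \S\ref{sec:data} we define the data attached to a variety of Kummer type, and in \S\ref{sec:extend} we extend them over a base. Smooth models are constructed in \S\ref{sec:models}. In \S\ref{sec:modular} we show that the construction applies to every $X$, and in \S\ref{sec:main} we deduce the results above.

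\section{Review of stability conditions on K3 surfaces}\label{sec:stab}

Let $S$ be a K3 surface over an algebraically closed field. We write $\tH(S)=H^0\oplus H^2(1)\oplus H^4(2)$ for its Mukai lattice, with $\ell$-adic or Betti coefficients. We write $N(S)=\Z\oplus\NS(S)\oplus\Z$ for the algebraic Mukai lattice, with $(r,c,s)^2=c^2-2rs$. It has signature $(2,\rho(S))$. A \emph{root} is a vector of square $-2$, and $u=(0,0,1)$ is the class of a point.

For a stability condition $\sigma=(Z,\cP)$ we view $Z$ as an element of $N(S)_\C$. We call $Z$ \emph{positive} if its real and imaginary parts span a positive definite plane. All our central charges are positive. The class of a stable object has square $\geq-2$. We call $\sigma$ \emph{geometric} if all the sheaves $\cO_x$ are stable of the same phase, and write $\Stab^\dagger(S)$ for the connected component containing the geometric stability conditions.

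The next two facts are in \cite[\S\S9--13]{Bri08}. Their proofs do not depend on the ground field; see also \cite{MYY18}.

\begin{enumerate}
\item[(B1)] Being geometric is an open condition. A geometric $\sigma$ has $Z=g\cdot e^{\beta+i\omega}$ with $g\in\mathrm{GL}_2^+(\R)$ and $\omega$ ample. It is determined by $Z$ and the phase of the points, and the points are the only stable objects of class $u$ with that phase. Every $\sigma\in\Stab^\dagger(S)$ is carried by an autoequivalence into the closure of the set of geometric stability conditions.
\item[(B2)] Fix a class $w$ of phase $\phi$. The classes $x$ of objects of $\cP(\phi)$ with $|Z(x)|\leq|Z(w)|$ form a finite set $\Sigma$. Let $\sigma'$ be close enough to $\sigma$. Then every $\sigma'$-semistable object of class $w$ and phase near $\phi$ lies in $\cP(\phi)$. Moreover, the $\sigma'$-stable factors of any object of $\cP(\phi)$ of class $w$ lie in $\cP(\phi)$.
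\end{enumerate}

Now let $B$ be the spectrum of a field or of a complete DVR, or a smooth connected affine complex variety. Let $\cS\to B$ be a smooth projective family of K3 surfaces. Let $N$ be a lattice of line bundle classes on $\cS/B$ containing a relatively ample one, and put $\Pi=\Z\oplus N\oplus\Z$. Each geometric fibre has an orthogonal projection $\pr:N(\cS_t)\to\Pi^\vee$, and $\pr(x)^2\geq x^2$.

We use stability conditions over $B$ in the sense of \cite{BLMNPS21}, with central charge in $\Pi_\C$. They have the following properties; see in particular \S\S21, 22 and 25 there.

\begin{enumerate}
\item[(F1)] For $\omega$ relatively ample and $T\gg0$, the geometric stability conditions with charge $e^{iT\omega}$ form a stability condition over $B$. (The Bogomolov inequality holds on K3 surfaces in every characteristic, since stable sheaves have $v^2\geq-2$.)
\item[(F2)] Suppose that $\sigma$ has the support property for a quadratic form $q$. Then a neighbourhood of $\sigma$ is a covering space of a connected component of the set of charges whose kernel is negative definite for $q$.
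\item[(F3)] Semistability is open in families. The semistable objects of given class and phase form an algebraic stack of finite type over $B$. If they are all stable, this is a $\mathbb G_m$-gerbe over a proper algebraic space.
\item[(F4)] If $B$ is the spectrum of a DVR, there is a heart in $D^b(\cS)$ whose torsion-free objects are the families of objects in the fibrewise hearts. Every semistable object on the generic fibre extends to a family of semistable objects.
\item[(F5)] If $Z\in\Pi\otimes\Q(i)$, the class $\mathrm{Im}(-Z/Z(w))\in w^\perp$ defines a determinant $\Q$-line bundle $\lambda_\sigma$ on the stack of semistable objects of class $w$. Scalar automorphisms act trivially on it, and it has non-negative degree on every proper curve in a fibre \cite[\S3]{BM14}.
\end{enumerate}

Let $\Delta\subset\Pi^\vee$ be a set of vectors of square $\geq-2$ which contains the projections of all roots of all geometric fibres. Let $P_\Delta\subset\Pi_\C$ be the set of positive charges that vanish on no element of $\Delta$. We will repeatedly use the following finiteness: for $Z$ in a compact set of positive charges, only finitely many $\delta\in\Pi^\vee$ satisfy $\delta^2\geq-2$ and $|Z(\delta)|\leq C$. In particular $P_\Delta$ is open.

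\begin{lemma}\label{lem:cover}
Paths in $P_\Delta$ lift uniquely to paths of stability conditions over $B$, given a lift of the starting point.
\end{lemma}

\begin{proof}
For $Z_0\in P_\Delta$, choose $m>0$ with $m\leq|Z_0(\delta)|$ for all $\delta\in\Delta$. Put $q(x)=x^2+2m^{-2}|Z_0(x)|^2$. Then $q$ is non-negative on the projection of every class of square $\geq-2$, hence on all stable objects for any stability condition. It is negative definite on the kernel of every $Z$ near $Z_0$. So (F2) applies, with the same $q$, to all stability conditions whose charge lies in a fixed neighbourhood of $Z_0$.
\end{proof}

\begin{lemma}\label{lem:isotropic}
Let $x\in N(S)$ be primitive and isotropic. If some semistable object of class $x$ is not stable, then there is a root $\delta$ with $Z(\delta)/Z(x)\in(0,1)$.
\end{lemma}

\begin{proof}
The classes of the stable factors lie in the space $Z^{-1}(\R Z(x))$, which has signature $(1,\rho(S))$. If none is a root, they all lie in the same half of its closed positive cone. Their sum $x$ is isotropic, so they are all proportional to $x$. This contradicts primitivity.
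\end{proof}

\section{Kummer data and their moduli spaces}\label{sec:data}

Let $\kappa$ be an algebraically closed field of good characteristic.

\begin{definition}
A \emph{Kummer datum} $(S,Q,\sigma,w)$ over $\kappa$ consists of a K3 surface $S$, such that $\NS(S)$ contains a hyperbolic plane $U$, together with the following.
\begin{enumerate}
\item[(D1)] A negative definite sublattice $L\subset N(S)$ of rank $16$. We require that $L$ has no roots, that $L^\vee/L$ is a $2$-group, and that non-zero vectors of $L^\vee$ have square $\leq-2$. We also require that $L\otimes\Z_2$ is primitive in $\tH(S,\Z_2)$, and that all vectors in its orthogonal complement have square divisible by $4$. Let $\iota$ be the involution equal to $-1$ on $L$ and to $1$ on $L^\perp$.
\item[(D2)] A Fourier--Mukai autoequivalence $Q$ and an isomorphism of kernels $\epsilon:Q^2\cong\mathrm{id}$ with $Q\epsilon=\epsilon Q$. We require that $Q$ acts as $\iota$ on $\tH(S,\Q_\ell)$ for all $\ell\neq\chr\kappa$, and that it preserves the trace maps $\Ext^2(E,E)\to H^2(S,\cO_S)$.
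\item[(D3)] A $Q$-invariant $\sigma=(Z,\cP)\in\Stab^\dagger(S)$ with $Z\in N(S)\otimes\Q(i)$.
\item[(D4)] A primitive $\iota$-invariant class $w\in N(S)$ with $w^2=4(n+1)$, and a choice of phase $\phi$ for $Z(w)$.
\end{enumerate}
The datum is \emph{generic} if $w$ is not the sum of two $\iota$-invariant classes of non-zero objects of $\cP(\phi)$. A \emph{datum over $B$} consists of such objects defined over $B$ which induce a Kummer datum on each geometric fibre.
\end{definition}

An \emph{equivariant object} is a pair $(E,\alpha)$, where $\alpha:QE\to E$ satisfies $\alpha\circ Q\alpha=\epsilon_E$. The groups $\Ext^i(E,E)$ then carry an involution. We call $(E,\alpha)$ \emph{simple} if its only invariant endomorphisms are the scalars. The choice of $\epsilon$ is immaterial over $\kappa$: it is unique up to a scalar, which can be absorbed by rescaling $\alpha$.

Kernels and images of equivariant morphisms in $\cP(\phi)$ are equivariant. Hence, for a generic datum, every non-zero morphism between equivariant objects of class $w$ in $\cP(\phi)$ is an isomorphism, and all such objects are simple.

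Here is the basic example. Let $A$ be a complex abelian surface with Kummer surface $S$. We have $D^b(S)\cong D^b([A/\pm1])$ by \cite{BKR01}, and we let $Q$ be the tensor product with the sign character. Write $\Ind$ and $\Res$ for push-forward and pull-back along the double cover $A\to[A/\pm1]$. Then $\Ind$ identifies $D^b(A)$ with the category of equivariant objects, also in families. Every $\tau$ in Bridgeland's component $\Stab^\dagger(A)$ induces a $Q$-invariant $\sigma\in\Stab^\dagger(S)$ with charge $Z_\tau\circ\Res$, for which $\Ind F$ is semistable if and only if $F$ is $\tau$-semistable \cite{MMS09}.

\begin{proposition}\label{prop:example}
Let $v=(1,0,-n-1)$ and suppose that $Z_\tau$ is rational. Then $(S,Q,\sigma,\Ind v)$ is a Kummer datum.
\end{proposition}

\begin{proof}
On even cohomology we have $\Res\Ind=2$ and $\Ind\Res=1+Q$. So $\Ind$ multiplies the pairing by $2$, and the invariant lattice has rank $8$. The functor $Q$ preserves traces because $-1$ preserves the $2$-form of $A$. Also $U\subset\NS(S)$, since $\rho(S)\geq12$.

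Let $L\subset\tH(S,\Z)$ be the anti-invariant lattice. As $\tH(S,\Z)$ is unimodular, $L$ is $2$-elementary and $L^\vee$ is the projection of $\tH(S,\Z)$. Let $C_a$, for $a\in A[2]$, be the exceptional curves. The two equivariant skyscraper sheaves at $a$ correspond to $\cO_{C_a}(d)$ and $\cO_{C_a}(d-1)[1]$ for some $d$, and $Q$ exchanges them. So $L_\Q$ has the orthogonal basis $e_a=(0,2C_a,m)$, with $m$ odd and $e_a^2=-8$.

We use three classical facts \cite[Chapters 3 and 14]{Huy16}. The orthogonal complement of the $C_a$ in $H^2(S,\Z)$ is $U(2)^3$. The only roots in their rational span are the $\pm C_a$. Finally, $\sum_{a\in H}C_a$ is divisible by $2$ for each affine hyperplane $H\subset A[2]$. The second fact shows that a root of $L$ would be $\pm e_a/2$, which is not integral.

An invariant class is orthogonal to $e_a$, so it has even rank. The class $o=\Ind v(\cO_A)$ is isotropic of rank $2$, and its first Chern class is in the span of the $C_a$. Thus every invariant class has the form $jo+j'u+(0,c,0)$ with $c\in U(2)^3$. Its square $c^2-4jj'$ is divisible by $4$. The class $\Ind v$ is invariant of rank $2$, hence primitive.

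Now let $x=(r,c,s)$ be integral, with projection $x_-\in L^\vee$, and put $t_a=(x,e_a)=2c\cdot C_a-mr$. Then $x_-^2=-\frac18\sum t_a^2$. This is an integer, because $(x+Qx)^2$ is divisible by $4$. Suppose that $x_-^2=-1$. The sixteen $t_a$ have the same parity, so two of them, say $t_a$ and $t_b$, equal $\pm2$ and the others vanish. If $H$ contains $a$ but not $b$, then $c\cdot\sum_{a'\in H}C_{a'}$ is odd, a contradiction.
\end{proof}

The purpose of (D1) is the following lemma. It applies to every specialisation of $S$, however much the Picard number jumps.

\begin{lemma}\label{lem:roots}
Suppose that $(S,L)$ satisfies \textup{(D1)}, and let $Z$ be a positive charge orthogonal to $L$. Let $\delta\in N(S)$ be a root.
\begin{enumerate}
\item We have $Z(\delta)\neq0$.
\item Let $\Pi\subset N(S)$ be a sublattice with $Z\in\Pi_\C$, and let $x\in\Pi$ be isotropic with $(x,\Pi)=\Z$. Then the projection of $\delta$ to $\Pi^\vee$ is not in $\Q x$.
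\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\delta_++\delta_-$ with $\delta_-\in L^\vee$ and $\delta_+\perp L$. Since $4\nmid\delta^2$, we have $\delta_-\neq0$, so $\delta_-^2\leq-2$ and $\delta_+^2\geq0$. If $Z(\delta)=0$, then $\delta_+$ lies in a negative definite space and therefore vanishes. Then $\delta\in L^\vee\cap N(S)=L$, which has no roots. This proves (1).

If the projection were $cx$, then $c\in\Z$, and $\delta-cx$ would be a root orthogonal to $\Pi$. This contradicts (1).
\end{proof}

Given a datum over $B$, let $\mathfrak Y$ be the stack of equivariant objects $(E,\alpha)$ with $E$ semistable of class $w$ and phase $\phi$. Semistable objects of the same phase have no negative $\Ext$ groups, so morphisms between them are represented by linear schemes. By (F3), $\mathfrak Y$ is algebraic and of finite type over $B$. The open substack of simple objects is a $\mathbb G_m$-gerbe over an algebraic space $Y$.

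\begin{proposition}\label{prop:smooth}
The space $Y$ is smooth and locally separated over $B$. The set $\Xi\subset Y\times_BY$ of pairs admitting a non-zero, non-invertible equivariant morphism is closed. An open subspace $O\subset Y$ is separated if $O\times_BO$ does not meet $\Xi$.
\end{proposition}

\begin{proof}
Let $R'\to R$ be a small extension of Artin local rings over $B$ with kernel $I$. Let $(E,\alpha)$ be a simple object over $R$, with closed fibre $E_0$. The obstruction to lifting $E$ lies in $\Ext^2(E_0,E_0)\otimes I$, and its trace is the obstruction to lifting $\det E$; see \cite{HT10,Ina11}. The trace vanishes because $w\in\Pi$.

The obstruction is invariant, since $Q$ is defined over $R'$. By (D2) and Serre duality, the invariant part of $\Ext^2(E_0,E_0)$ is dual to the invariant part of $\End(E_0)$, which is spanned by the identity. So the trace is injective on it, and $E$ lifts.

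The lifts form a torsor under $\Ext^1(E_0,E_0)\otimes I$, on which $Q$ and $\alpha$ define an affine involution. As $2$ is invertible, this has a fixed point. So $\alpha$ lifts to some $\alpha':QE'\to E'$. We have $\alpha'\circ Q\alpha'=(1+\nu)\epsilon$ with $\nu\in\End(E_0)\otimes I$. The relation $Q\epsilon=\epsilon Q$ shows that $\nu$ is invariant, hence a scalar. Then $(E',(1-\nu/2)\alpha')$ lifts $(E,\alpha)$. This proves smoothness.

Non-zero equivariant morphisms up to scalars are parametrised by a space $P$ that is proper over $Y\times_BY$. The isomorphisms form an open subspace of $P$, which is the diagonal $Y$, and $\Xi$ is the image of its complement. So $\Xi$ is closed, and the diagonal of $O$ is proper. Finally, $P\to Y\times_BY$ is a closed immersion over the open set where the space of equivariant morphisms has dimension at most $1$. So the diagonal of $Y$ is an immersion.
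\end{proof}

The bundle $\lambda_\sigma$ descends to $Y$. A quasi-universal complex defines the usual Mukai homomorphism $\theta:w^\perp\to H^2(Y,\Q_\ell(1))$.

\begin{definition}\label{def:modular}
A variety $X/\kappa$ of Kummer type is \emph{modular} if there are a generic Kummer datum over $\kappa$ and an abelian variety $J$ such that:
\begin{enumerate}
\item $X\times J$ is a Galois \'etale cover, of degree $(n+1)^4$, of a connected component $Y^\circ$ of $Y$;
\item for each $\ell\neq\chr\kappa$, the map $\theta$ induces an isomorphism from $(L\oplus\Z w)^\perp\subset\tH(S,\Q_\ell)$ to $H^2(X,\Q_\ell(1))$, and for odd $\ell$ it identifies the $\Z_\ell$-lattices.
\end{enumerate}
\end{definition}

This property is preserved by extensions of algebraically closed fields.

\section{Extending Kummer data over a base}\label{sec:extend}

Let $(S,Q,\sigma,w)$ be a Kummer datum, not necessarily generic. Let $\Pi=\Z\oplus N\oplus\Z$ be a primitive sublattice of $N(S)$ that contains $L$ and $w$ and satisfies $Z\in\Pi_\C$. It is stable under $\iota$. Put
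\[
\Delta_0=\{\delta\in\Pi^\vee:\delta^2\geq-2\},\qquad \Delta=\{\delta\in\Delta_0:Z(\delta)\neq0\}.
\]
By Lemma \ref{lem:roots}, $\Delta$ contains the projection of every root, on $S$ and on every fibre of a family to which $N$ extends. Let $V\subset P_\Delta$ be a convex $\iota$-stable open neighbourhood of $Z$. Then $\sigma$ deforms uniquely to stability conditions $\sigma(Z')$ for $Z'\in V$.

We say that the datum is \emph{in position} if $\sigma(Z_1)$ is geometric for some $Z_1=g\cdot e^{\beta+i\omega}\in V$. After perturbing $Z_1$, we may and will assume that $\beta,\omega\in N_\Q$ and that
\begin{equation}\label{eq:general}
(e^{\beta+it\omega},\delta)\notin[-1,0]\quad\text{for all }t\geq1\text{ and all }\delta\in\Delta_0\setminus\Q u.
\end{equation}
To see this, let $\delta=(r,c,s)$. The imaginary part of the pairing is $t\omega\cdot(c-r\beta)$, and its vanishing is a non-trivial condition on $(\beta,\omega)$. Locally, only finitely many $\delta$ matter for bounded $t$. If the imaginary part vanishes and $r=0$, the pairing does not depend on $t$. If it vanishes and $r\neq0$, then by the Hodge index theorem
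\begin{equation}\label{eq:large}
2r\,(e^{\beta+it\omega},\delta)=\delta^2-(c-r\beta)^2+r^2t^2\omega^2\geq r^2t^2\omega^2-2,
\end{equation}
so the pairing has absolute value greater than $1$ once $t^2\omega^2>4$.

Varying $s$ in \eqref{eq:general} shows that
\begin{equation}\label{eq:omega}
\omega\cdot c\neq0\quad\text{for all non-zero }c\in N^\vee\text{ with }c^2\geq-2.
\end{equation}

\begin{proposition}\label{prop:extend}
Suppose that the datum is in position, and that either
\begin{enumerate}
\item[(a)] $B=\Spec\cO_K$, with $\cO_K$ complete and $k$ algebraically closed of good characteristic, and $b=\Spec\bar K$; or
\item[(b)] $B$ is a smooth connected affine complex variety and $b\in B(\C)$.
\end{enumerate}
Let $\cS\to B$ be a smooth projective family with $\cS_b=S$, such that $N$ extends to $\cS$ and $\omega$ is relatively ample. Then the datum extends over $B$, after a finite extension of $K$ in case \textup{(a)}, and after passing to an \'etale neighbourhood of $b$ in case \textup{(b)}.

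In case \textup{(a)} no extension is needed if $\chr K=0$ and $G_K$ acts trivially on $H^2(S,\Q_\ell)$ for some $\ell\neq p$.
\end{proposition}

\begin{proof}
Condition (D1) passes to all fibres by smooth and proper base change, so Lemma \ref{lem:roots} applies to them.

\emph{Step 1: the stability condition.} Start from the stability condition (F1) with charge $e^{iT\omega}$. Move the charge along straight segments, in the parameters $(\beta,\omega)$, to $e^{\beta+iT\omega}$ and then to $e^{\beta+i\omega}$. By \eqref{eq:general}--\eqref{eq:omega}, no $\delta\in\Delta_0\setminus\Q u$ takes a value in $[-1,0]$ along this path. So the path lies in $P_\Delta$, and it lifts by Lemma \ref{lem:cover}.

By Lemmas \ref{lem:isotropic} and \ref{lem:roots}(2), semistable objects of class $u$ are stable along the path. Stability is open and semistability is closed, so the points of every fibre remain stable. After applying a suitable lift of $g$, we obtain a stability condition over $B$ with charge $Z_1$. It is geometric on every fibre and, by (B1), equals $\sigma(Z_1)$ at $b$. Deforming it over $V$ extends every $\sigma(Z')$, and in particular $\sigma$, over $B$.

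\emph{Step 2: the functor.} Let $\cS'\to B$ be the moduli space of $\sigma(\iota Z_1)$-semistable objects of class $\iota u$, whose phase is that of the points in $\sigma(Z_1)$. These objects are stable by Lemmas \ref{lem:isotropic} and \ref{lem:roots}(2), and by \eqref{eq:general} applied to $\iota\pr(\delta)$. So $\cS'$ is proper. It is smooth by the trace argument of Proposition \ref{prop:smooth}, and it carries a universal family because $(\iota u,\Pi)=\Z$.

On $S$ we have $Q\sigma(Z_1)=\sigma(\iota Z_1)$. So $x\mapsto Q\cO_x$ is an isomorphism $S\cong\cS'_b$, and $\cS'$ is a family of K3 surfaces. The universal family defines a functor $\Phi:D^b(\cS')\to D^b(\cS)$. It is an equivalence on each fibre by Mukai's argument, which works in any characteristic because the Kodaira--Spencer map is an isomorphism; see \cite[Chapter 16]{Huy16} and \cite{LO15}.

At $b$ we have $\Phi_b=Q\circ(-\otimes M)$ for a line bundle $M$. This extends to $\cS'$, since $M^{-1}$ is the determinant of the class $\Phi^{-1}(\iota v(\cO))$. After twisting the universal family, we may assume that $\Phi_b=Q$.

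The classes $\Phi^{-1}\iota x$, for $x\in\Pi$, now extend $\Pi$ to $\cS'$. On each fibre of $\cS'$, the stability condition $\Phi^{-1}\sigma(\iota Z_1)$ is geometric with charge $Z_1$. By (B1), $\omega$ is relatively ample on $\cS'$.

We claim that $S\cong\cS'_b$ extends to $\cS\cong\cS'$. In case (a) this isomorphism is defined over a finite extension of $K$ and preserves $\omega$, so it extends by the theorem of Matsusaka--Mumford \cite{MM64}. Under the last hypothesis of the proposition, $G_K$ acts trivially on the cohomology of both generic fibres, since $\Phi$ is defined over $K$. Automorphisms of a K3 surface act faithfully on cohomology, so the isomorphism is then defined over $K$.

In case (b), $\Phi^{-1}\iota$ is an isomorphism of variations of Hodge structure which is the identity at $b$. By the local Torelli theorem, the unramified $B$-scheme of polarised isomorphisms $\cS\cong\cS'$ is \'etale at the given point. This proves the claim.

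We may thus write $Q=\Phi$. It acts as $\iota$ on the cohomology of each fibre, and $Q\sigma(Z_1)=\sigma(\iota Z_1)$ on each fibre by (B1). By continuity $Q\sigma(Z')=\sigma(\iota Z')$ for all $Z'\in V$. In particular $Q\sigma=\sigma$.

\emph{Step 3: the remaining conditions.} The functor $Q^2$ fixes $\sigma(Z_1)$ and $u$, so it sends points to points. It is therefore given by an automorphism of $\cS$ and a line bundle. Both are trivial at $b$, and the automorphism and Picard schemes of $\cS/B$ are unramified and separated. So $Q^2\cong\mathrm{id}$, after shrinking $B$ in case (b).

Choose such an isomorphism $\epsilon$. Then $Q\epsilon=c\,\epsilon Q$ for a unit $c$ on $B$, and $c^2=1$ because $Q^2\epsilon=\epsilon Q^2$. Since equivalences commute with Serre duality, $Q$ multiplies the trace maps by a unit $c'$ on $B$, and again $c'^2=1$. Both signs equal $1$ at $b$, hence everywhere.

The class $w$ stays primitive at all primes invertible on $B$, and also at $p$ because $p\nmid w^2$. Finally, $U\subset\NS(\cS_t)$, by specialisation in case (a) and because $\rho\geq16$ in case (b).
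\end{proof}

\section{Constructing smooth models}\label{sec:models}

In this section $\cO_K$ is complete with uniformiser $\varpi$, and $k$ is algebraically closed of good characteristic.

Consider a Kummer datum over $\cO_K$ that is generic over $\bar K$. It need not be generic over $k$. So we choose a stability condition $\sigma'$ on $\cS_k$, close to $\sigma_k$, with a rational $\iota$-invariant charge $Z'$. We require that $Z'(x)/Z'(w)\notin\R$ for all invariant $x\in\Sigma\setminus\Q w$, where $\Sigma$ is as in (B2). Then $\sigma'$ is $Q$-invariant, and $(\cS_k,Q_k,\sigma',w)$ is a generic datum.

Although $\sigma'$ need not lift to $\cO_K$, we can define an open subspace $\cY\subset Y$ by removing the $\sigma'$-unstable objects from the special fibre. By (B2), $\cY_k$ is the moduli space of the new datum. By Proposition \ref{prop:smooth}, $\cY$ is smooth, separated and of finite type over $\cO_K$.

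\begin{proposition}\label{prop:proper}
If a connected component of $\cY_K$ is proper over $K$, then its closure $\cY^\circ$ in $\cY$ is smooth and proper over $\cO_K$.
\end{proposition}

\begin{proof}
Since $\cY$ is regular, $\cY^\circ$ is one of its connected components. Choose a flat compactification of $\cY^\circ$ with the same generic fibre \cite{CLO12}. Each closed point of its special fibre is the specialisation of a point over a finite extension of $K$. So it suffices to extend such points to integral points of $\cY$.

After enlarging $K$, we are given an equivariant object $(E_K,\alpha)$. By a \emph{lattice} we mean an extension of it to an $\cO_K$-point of $\mathfrak Y$. We must find a lattice whose special fibre is $\sigma'$-semistable. We work in the heart (F4), and use that the morphisms between two torsion-free objects form a finite free $\cO_K$-module.

\emph{Lattices exist.} Extend $E_K$ to a semistable family $E$. The family $E\oplus QE$ is equivariant, and $(E_K,\alpha)$ is a direct summand of its generic fibre. A multiple of the projector by a power of $\varpi$ extends to an endomorphism of $E\oplus QE$. Its kernel $E'$ and image $E^0$ are torsion-free, so
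\[
0\to E'_k\to(E\oplus QE)_k\to E^0_k\to0
\]
is exact. All three terms have phase $\phi$ and the middle one is semistable, so all are semistable. The composite $QE'\to Q(E\oplus QE)\cong E\oplus QE\to E^0$ vanishes over $K$, hence vanishes. So $\alpha$ extends to $QE^0\to E^0$. The relation $\alpha\circ Q\alpha=\epsilon$ holds because it holds over $K$.

\emph{Lattices are a bounded distance apart.} Consider the stack of tuples $(E,E',f,g,c)$, where $E$ and $E'$ are points of $\mathfrak Y$, the equivariant morphisms $f:E\to E'$ and $g:E'\to E$ are non-zero on each fibre, and $gf=c\cdot\mathrm{id}$. It is of finite type over $\cO_K$. By genericity, the function $c$ is invertible on its generic fibre. Hence $c$ divides $\varpi^m$ for some fixed $m$.

\emph{Langton's algorithm.} Suppose that no lattice is $\sigma'$-semistable. Given a lattice $E^i$, let $F^i\subset E^i_k$ be the maximal $\sigma'$-destabilising subobject, and let $G^i$ be the quotient. Both lie in $\cP(\phi)$ by (B2), and both are equivariant by uniqueness. Then $E^{i+1}=\ker(E^i\to G^i)$ is again a lattice, and there is an exact sequence
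\[
0\to G^i\to E^{i+1}_k\to F^i\to0.
\]
It shows that the $\sigma'$-phase of $F^{i+1}$ is at most that of $F^i$, and that $F^{i+1}\to F^i$ is injective if they are equal. The classes of the $F^i$ lie in the finite set $\Sigma$. So, after discarding finitely many terms, all the maps $F^{i+1}\to F^i$ are isomorphisms. Hence so are the maps $G^i\to G^{i+1}$.

Let $g:E^i\to E^0$ be the inclusion, and let $f:E^0\to E^i$ be multiplication by $\varpi^i$. On the special fibre, $g$ induces $F^i\cong F^0$ and $f$ induces $G^0\cong G^i$, so both are non-zero. But $gf=\varpi^i$, which is impossible for $i>m$.
\end{proof}

The next two lemmas let us pass from $\cY^\circ$ to its hyperk\"ahler factor.

\begin{lemma}\label{lem:birational}
Let $\cW$ and $\cW'$ be smooth proper models, over an excellent DVR, of a geometrically connected variety $W$ with trivial canonical bundle.
\begin{enumerate}
\item The birational map $\cW\dashrightarrow\cW'$ is an isomorphism at the generic points of the special fibres.
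\item If a $\Q$-line bundle on $W$ extends to a relatively nef bundle $\lambda$ on $\cW$ and to a relatively ample bundle $\lambda'$ on $\cW'$, then this map is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The special fibres are integral, so both models have nowhere vanishing relative volume forms. On $W$ these differ by a constant. By properness the map is defined at the generic point of the special fibre, so the constant is integral. By symmetry it is a unit. Thus the map is \'etale wherever it is defined, which proves (1).

For (2), let $\Gamma$ be the normalised closure of the graph, with projections $\pi$ and $\pi'$. By (1) we can write $\pi^*\lambda=\pi'^*\lambda'+D$ with $D$ exceptional for both. Then $D$ is $\pi'$-nef and $-D$ is $\pi$-nef, so $D=0$ by the negativity lemma. A curve contracted by $\pi$ is therefore also contracted by $\pi'$. As $\Gamma$ is finite over $\cW\times\cW'$, there is no such curve, and $\pi$ is an isomorphism. The morphism $\cW\to\cW'$ is now proper, birational and \'etale.
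\end{proof}

\begin{lemma}\label{lem:split}
Let $X$ be geometrically connected with trivial canonical bundle, let $J$ be an abelian variety, and let $\cW$ be a smooth proper model of $X\times J$. Then $J$ extends to an abelian scheme $\mathcal J$, and the projection extends to a smooth morphism $\cW\to\mathcal J$. In particular, $X$ has good reduction.
\end{lemma}

\begin{proof}
The representation $H^1(J_{\bar K},\Q_\ell)$ is unramified, so $\mathcal J$ exists by \cite{ST68}. The projection extends by the N\'eron mapping property.

Apply Lemma \ref{lem:birational}(1), over the local ring of $\mathcal J$ at the generic point of $\mathcal J_k$, to translation by the tautological point. It shows that the action $a:\mathcal J\times\cW\dashrightarrow\cW$ is defined at the generic point of the special fibre, and sends it to the generic point of $\cW_k$.

Let $\partial$ be an invariant vector field on $\mathcal J$, and let $\tilde\partial=(0,\partial)$ be the corresponding vector field on $X\times J$. Then $a^*\tilde\partial=da(\partial,0)$ is regular at that point. So $\tilde\partial$ has no pole along $\cW_k$, and it extends to $\cW$. Hence $\cW\to\mathcal J$ has surjective differential. The preimage of the zero section is a smooth proper model of $X$.
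\end{proof}

We use two known results about K3 surfaces over $K$.

\begin{enumerate}
\item[(K1)] Let $p=0$ or $p\geq5$. A K3 surface with unramified $H^2$, whose geometric N\'eron--Severi lattice contains $U$, has potentially good reduction. See \cite[Proposition 2.1 and Theorem 2.5]{Ito19}, which refines \cite{Mat15}, and see \cite[Theorem 1.3]{LM18} for $p=0$.
\item[(K2)] A K3 surface with good reduction and an ample class $\omega$ has a smooth model on whose special fibre $\omega$ is nef. See \cite[\S4]{LM18}, and \cite[\S2]{CLL19} for equicharacteristic $p$.
\end{enumerate}

\begin{theorem}\label{thm:special}
Let $X/K$ be of Kummer type. Suppose that $X_{\bar K}$ is modular, with datum $(S,Q,\sigma,w)$, and that $G_K$ acts on $H^2(X_{\bar K},\Q_\ell)$ through a finite quotient for some $\ell\neq p$.
\begin{enumerate}
\item $X$ has potentially good reduction.
\item Suppose that $\chr K=0$, and that $X$ has a smooth projective model $\cX$ on which $\lambda_\sigma|_X$ is relatively ample. Then $\cX_k$ is modular. Its datum can be chosen so that $\lambda_{\sigma'}|_{\cX_k}$ is arbitrarily close to the specialisation of $\lambda_\sigma|_X$.
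\end{enumerate}
\end{theorem}

\begin{proof}
We enlarge $K$ freely. Take $\Pi=N(S)$. By (B1) we may conjugate the datum by an autoequivalence so that it is in position. We may assume that $S$, its line bundles and the quasi-universal complex on $S\times X$ are defined over $K$. By Definition \ref{def:modular}(2), $\tH(S,\Q_\ell)$ is the sum of $H^2(X_{\bar K},\Q_\ell(1))$ and a space of algebraic classes. So we may assume that it is unramified.

By (K1) and (K2), $S$ has a smooth model $\cS$ such that $\omega$ is nef on $\cS_k$. A $(-2)$-curve on $\cS_k$ has non-zero projection to $N^\vee$, by Lemma \ref{lem:roots}. So it is not orthogonal to $\omega$, by \eqref{eq:omega}. Thus $\omega$ is relatively ample.

Propositions \ref{prop:extend} and \ref{prop:proper} now give a smooth proper model $\cY^\circ$ of $Y^\circ$. The cover $X\times J\to Y^\circ$ is Galois, of degree invertible in $k$. By Abhyankar's lemma and purity of the branch locus, after a further extension of $K$ it extends to a Galois \'etale cover $\cW\to\cY^\circ$. Lemma \ref{lem:split} gives (1).

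For (2), note that $\lambda_\sigma$ is relatively nef on $\cW$ by (F5). Since $H^1(X,\cO_X)=0$, its restriction to $X\times J$ is the sum of $\lambda_\sigma|_X$ and a nef class on $J$. After adding the pull-back of an ample class on $\mathcal J$, it is nef on $\cW$ and ample on $\cX\times\mathcal J$. So $\cW\cong\cX\times\mathcal J$ by Lemma \ref{lem:birational}(2).

Thus $\cX_k\times\mathcal J_k$ covers the component $\cY^\circ_k$ of the moduli space of $(\cS_k,Q_k,\sigma',w)$. The condition on $\theta$ follows by smooth and proper base change. Finally, $\lambda_{\sigma'}$ depends continuously on $\sigma'$.
\end{proof}

\section{Every variety of Kummer type is modular}\label{sec:modular}

We first treat a very general complex variety. This case is essentially the result of Bayer--Perry--Pertusi--Zhao described in \cite{Per26}. We include a proof because we need it in the precise form of Definition \ref{def:modular}.

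\begin{proposition}\label{prop:generic}
Let $(X,h)$ be a polarised complex variety of Kummer type. There is a non-empty analytic open set of polarised deformations of $(X,h)$ whose very general member is modular, with $\lambda_\sigma$ a positive multiple of the polarisation.
\end{proposition}

\begin{proof}
\emph{Step 1: a starting point.} By parallel transport, write $h=\eta+j\delta$ in $H^2(K_n(A),\Z)=H^2(A,\Z)\oplus\Z\delta$, where $\delta^2=-2(n+1)$. Then $\eta^2>0$, and we may deform the complex torus $A$ so that $\eta$ is ample. Now $h$ is an algebraic class in the positive cone. After applying a monodromy operator, we may assume that it lies in the closure of the movable cone \cite[\S6]{Mar11}.

Let $v=(1,0,-n-1)$. We recall the results of Yoshioka \cite{Yos16}. For $v$-generic $\tau'\in\Stab^\dagger(A)$, the moduli space $M_{\tau'}(v)$ is smooth and projective. Its Albanese fibre $K_{\tau'}(v)$ is of Kummer type, and the Mukai map $v^\perp\to H^2(K_{\tau'}(v),\Z)$ is a Hodge isometry. The map $\tau\mapsto\lambda_\tau$ matches the walls and chambers for $v$ with a wall and chamber structure on the positive cone of $v^\perp\cap N(A)$. Inside the positive cone, the closed movable cone of $K_n(A)$ is a union of closed chambers. The corresponding varieties $K_{\tau'}(v)$ are birational to $K_n(A)$, compatibly with the Mukai maps.

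Let $\xi\in v^\perp$ correspond to $h$. Choose $\tau\in\Stab^\dagger(A)$ with a rational charge spanning the plane $\langle v,\xi\rangle$; it exists by \cite[\S15]{Bri08}. Then $\lambda_\tau$ is a positive multiple of $\xi$. Choose a generic $\tau'$ near $\tau$ whose chamber lies in the movable cone, and put $Y_0=M_{\tau'}(v)$ and $X_0=K_{\tau'}(v)$.

Birational maps induce parallel transport operators \cite[\S3]{Mar11}. So there is a parallel transport operator from $X$ to $X_0$ taking $h$ to $\xi$. The action of $A\times\widehat A$ gives a Galois \'etale cover $X_0\times A\times\widehat A\to Y_0$ of degree $(n+1)^4$. Indeed, the induced action on the Albanese variety depends only on $v$, so it can be computed on $A^{[n+1]}\times\widehat A$.

\emph{Step 2: deforming the datum.} Let $(S,Q,\sigma,w)$ be the datum attached to $\tau$ by Proposition \ref{prop:example}. Let $\Pi$ be the saturation of $L\oplus\Z w\oplus\Z\Ind\xi$. It has signature $(2,16)$. Its discriminant group has at most six generators, because its orthogonal complement has rank $6$. So $\Pi$ contains a copy of $U$ \cite[Corollary 1.13.5]{Nik79}. Let $x\in U$ be primitive and isotropic.

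For a general $Z_1\in\Pi_\C$ near $Z$, all $\sigma(Z_1)$-semistable objects of class $x$ are stable, by Lemmas \ref{lem:isotropic} and \ref{lem:roots}(2). They are parametrised by a K3 surface derived equivalent to $S$ \cite[\S7]{BM14}. Replace $S$ by this surface and transport the datum. After twisting by a line bundle we have $\Pi=\Z\oplus N\oplus\Z$, and the datum is in position.

Let $\cS\to B$ be an algebraic family which at $b\in B$ is the universal deformation of $S$ preserving $N$. Then $B$ is smooth of dimension $4$. By Proposition \ref{prop:extend}(b), we may assume that the datum extends over $B$.

\emph{Step 3: deforming the moduli space.} The space $Y\to B$ is smooth, and $Y_0$ is a compact open subset of its fibre at $b$. The set $Y_0\times Y_0$ does not meet the closed set $\Xi$ of Proposition \ref{prop:smooth}. So $Y_0$ has a Hausdorff analytic neighbourhood in $Y$, which we may take to be proper over a small ball around $b$. Its fibres $Y_t^\circ$ are small deformations of $Y_0$.

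The \'etale cover of $Y_0$ deforms with it. Since $H^0(X_0,T_{X_0})=H^1(X_0,\cO_{X_0})=0$, the deformed cover is a product $X_t\times J_t$, where $X_t$ deforms $X_0$ and $J_t$ is a torus. The map
\[
\theta:(L\oplus\Z w)^\perp\otimes\Z[\tfrac12]\to H^2(X_t,\Z[\tfrac12])
\]
is an isomorphism at $t=b$, where it is the composite of $\Res$ with the Mukai map of $A$. So it is an isomorphism for all $t$. It is a morphism of Hodge structures. By the local Torelli theorem, $(X_t)$ is therefore the universal deformation of $X_0$ preserving $\xi$.

For very general $t$ we have $N(\cS_t)=\Pi$. The invariant part of $\Pi$ has rank $2$, the charge $Z$ is injective on its real span, and $w$ is primitive. So the datum at $t$ is generic. Hence $Y_t$ is separated, and $Y_t^\circ$ is one of its connected components. Being a compact K\"ahler algebraic space, $Y_t^\circ$ is projective. Thus $X_t$ is modular.

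The group $\NS(X_t)$ has rank one, and $\lambda_\sigma|_{X_t}$ is a nef positive multiple of $\xi$. So $\xi$ is ample on $X_t$. By Step 1 and \cite[\S7]{Mar11}, $(X_t,\xi)$ is a polarised deformation of $(X,h)$.
\end{proof}

\begin{theorem}\label{thm:modular}
Every variety $X$ of Kummer type over an algebraically closed field $\kappa$ of good characteristic is modular. If $\chr\kappa=0$, then the ray of $\lambda_\sigma|_X$ can be taken arbitrarily close to that of any given ample class $h$.
\end{theorem}

\begin{proof}
Suppose that $\chr\kappa=0$, and embed $X$ by a multiple of $h$. This gives a $\kappa$-point of a smooth connected $\bar\Q$-variety $H$, namely a component of the locus of the Hilbert scheme which parametrises the polarised deformations of $X$. By Proposition \ref{prop:generic} and Baire's theorem, there is a complex point over the generic point of $H$ whose fibre is modular, with $\lambda_\sigma$ a positive multiple of the polarisation.

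Choose a morphism $\Spec\kappa[[s]]\to H$ that extends the point $X$ and dominates $H$. The algebraic closure of $\kappa(\!(s)\!)$ has transcendence degree at least that of $\C$, so $\C$ embeds in it over $\bar\Q(H)$. Thus the geometric generic fibre of the family over $\kappa[[s]]$ is modular. Both assertions follow from Theorem \ref{thm:special}(2).

If $\chr\kappa>0$, choose a projective lift $\cX$ of $X$. By the first case, its geometric generic fibre is modular, and we may take $\lambda_\sigma$ to be relatively ample on $\cX$. Apply Theorem \ref{thm:special}(2) again.
\end{proof}

\section{Main results}\label{sec:main}

In both theorems we may assume that $\cO_K$ is complete and $k$ is algebraically closed, so that $G_K=I_K$. Indeed, by Artin approximation, a smooth model over the completion of an excellent Henselian DVR gives one over that DVR. A model over the strict Henselisation descends to a finite unramified extension. In both theorems, the cohomological conditions are necessary by smooth and proper base change.

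\begin{proof}[Proof of Theorem \ref{thm:A}]
Theorems \ref{thm:modular} and \ref{thm:special}(1) show that (1) implies (3). It remains to show that (2) implies (1).

Let $q^\vee\in H^4$ be the class dual to the Beauville--Bogomolov form. By \cite[Theorem 1.1]{OG21}, the map
\[
\textstyle\bigwedge^2H^3\to H^{4n-2},\qquad x\wedge y\mapsto x\cup y\cup(q^\vee)^{n-2},
\]
is surjective. This also holds when $\chr K>0$, since the cohomology ring is that of a lift. By the Fujiki relation, $I_K$ preserves $q^\vee$ up to roots of unity. So (2) implies that an open subgroup of $I_K$ acts trivially on $H^{4n-2}$, and hence on $H^2$.
\end{proof}

For Theorem \ref{thm:B} we first descend the K3 surface to $K$.

\begin{lemma}\label{lem:descend}
Suppose that $\chr K=0$, and that $G_K$ acts trivially on $H^2(X_{\bar K},\Q_{\ell_0})$ for some $\ell_0\neq p$. Let $(S,Q,\sigma,w)$ be a datum for $X_{\bar K}$. Then $S$ descends to a K3 surface over $K$ with trivial Galois action on $H^2(S,\Q_{\ell_0})$.
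\end{lemma}

\begin{proof}
By the proof of Theorem \ref{thm:special}, there is a finite Galois extension $K'/K$ over which $S$ and $\theta$ are defined, and over which $S$ has a smooth projective model $\cS$. Let $\gamma\in G_K$. For any prime $\ell$, write $\rho_\ell(\gamma)$ for its action on $H^2(X_{\bar K},\Q_\ell(1))$, and $\gamma_*:\tH(S,\Z_\ell)\to\tH(S^\gamma,\Z_\ell)$ for transport of structure. The conjugate datum has a Mukai map $\theta^\gamma$ satisfying $\theta^\gamma\gamma_*=\rho_\ell(\gamma)\theta$.

Embed a countable algebraically closed field of definition of all these objects in $\C$. Both $\theta$ and $\theta^\gamma$ are induced by algebraic cycles. So we obtain an isomorphism of rational Hodge structures
\[
\Psi:\tH(S,\Q)\to\tH(S^\gamma,\Q)
\]
by using $\gamma_*$ on $L\oplus\Z w$ and $(\theta^\gamma)^{-1}\theta$ on the orthogonal complement. Its $\ell$-adic realisation is
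\[
\gamma_*\circ g_\ell,\qquad\text{where}\quad g_\ell=\mathrm{id}\oplus\theta^{-1}\rho_\ell(\gamma)^{-1}\theta.
\]
Since $g_{\ell_0}=1$, the map $\Psi$ is a graded isometry that preserves ample classes. We claim that it is integral.

By Buskin's theorem \cite{Bus19}, every rational Hodge isometry between projective K3 surfaces is induced by an algebraic cycle. The models $\cS$ and $\cS^\gamma$ have the same special fibre, and $\gamma_*$ induces the identity on its cohomology. Specialising the cycle, we see that the maps $g_\ell$ for $\ell\neq p$ are induced by a single correspondence on $\cS_k$. By the Lefschetz formula they all have the same trace, which is that of the identity.

For $\ell\neq p$, the map $g_\ell$ also has finite order, because $G_{K'}$ acts trivially on $\tH(S,\Q_\ell)$. So $g_\ell=1$. If $p>0$, the lattice $L\oplus\Z w$ has discriminant prime to $p$, and $\theta$ identifies the $\Z_p$-lattices. Hence $g_p$ preserves $\tH(S,\Z_p)$. This proves the claim.

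By the Torelli theorem there is a unique isomorphism $f_\gamma:S\to S^\gamma$ over $\bar K$ which induces $\gamma_*$ on $\ell_0$-adic cohomology. By uniqueness, the $f_\gamma$ satisfy the cocycle condition, and for $\gamma\in G_{K'}$ they agree with the given $K'$-structure. Galois descent gives the required surface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume (1). Choose a datum for $X_{\bar K}$ that is in position, and descend $S$ to $K$ by Lemma \ref{lem:descend}. It has potentially good reduction and unramified $H^2$. By \cite[Theorem 1.3]{LM18} it therefore has good reduction over $K$. In particular it has a $K$-point, so all its line bundles are defined over $K$.

As in the proof of Theorem \ref{thm:special}, there is a smooth model $\cS$ on which $\omega$ is relatively ample. By the last assertion of Proposition \ref{prop:extend}, the datum extends over $\cO_K$ itself.

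Apply Proposition \ref{prop:proper} to the component of $\cY_K$ lying under $Y^\circ$. The resulting $\cY^\circ$ is connected, smooth and proper over a strictly Henselian ring, so its fibres are geometrically connected. Thus it is a model of $Y^\circ$.

Over a finite extension of $\cO_K$ we constructed an \'etale cover $\cW$ of $\cY^\circ$ with generic fibre $X\times J$. Finite \'etale covers of $\cY^\circ$, and of its base change, are equivalent to those of $\cY^\circ_k$. So $\cW$ descends to $\cO_K$.

Choose a section of $\cW$, and let $J_0$ be the Albanese variety of $\cW_K$. It has good reduction by \cite{ST68}, and the Albanese map extends to $\cW\to\mathcal J_0$. This map is smooth, since after base change it is a translate of the map in Lemma \ref{lem:split}. Its fibre over the zero section is a smooth proper model of a variety $X'/K$, and there is an isomorphism $f:X_{\bar K}\to X'_{\bar K}$.

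The group $G_K$ acts trivially on the full $\ell$-adic cohomology of both $X$ and $X'$. So, for each $\gamma\in G_K$, the automorphism $f^{-1}f^\gamma$ acts trivially on $H^*(X_{\bar K},\Q_\ell)$. The automorphism group of a variety of Kummer type in characteristic zero acts faithfully on its total cohomology, by \cite{Ogu20} and the deformation invariance of \cite[Theorem 2.1]{HT13}. Thus $f$ is defined over $K$, and $X\cong X'$ has good reduction.
\end{proof}

\begin{proof}[Proof of the Corollary]
Choose a datum for $X$ over $\bar\Q$. The map $\theta$ identifies the rational transcendental Hodge structures of $S$ and $X$, so $S$ has complex multiplication. Hence $H^2(S,\Q_\ell)$ is potentially unramified at every place not dividing $\ell$; see the proof of \cite[Theorem 6.3]{Mat15}. The same is then true of $H^2(X_{\bar\Q},\Q_\ell)$, and Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
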